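\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\id{\mathrm{id}}
\def\dist{\mathrm{dist}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{question}[proposition]{Question}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}

\begin{document}
\title{Analytic conservative flows without periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a real-analytic hypersurface of $\R^4$, diffeomorphic to the sphere, which has no closed characteristic. We also construct, on every closed orientable $3$-manifold, a nowhere vanishing, volume-preserving, real-analytic vector field without periodic orbit. Thus the Hamiltonian and the volume-preserving Seifert conjectures are false in dimension three, even in the analytic category. The proof provides a conservative version of Kuperberg's self-insertion.
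\end{abstract}

\tableofcontents

\section{Statement of the main theorems}

How much does analyticity constrain a conservative system of low dimension? Birkhoff \cite{Bi41} expected that an analytic area-preserving map with the least possible number of periodic points must be a rotation. Berger \cite{Be22,Be24} showed that this is false, by realizing analytically the smooth constructions of Anosov and Katok \cite{AK70}; see also Delaporte \cite{De25,De26}. Such maps model the return maps of Hamiltonian flows with two degrees of freedom. On the disk and on the sphere, topology forces them to have a fixed point.

For the flows themselves no such obstruction is available, and a more basic question arises: must an analytic conservative flow on the $3$-sphere have a periodic orbit at all? We are going to show that the answer is no, both for energy levels in $\R^4$ (Theorem~\ref{mainA}) and for volume-preserving flows on any closed orientable $3$-manifold (Theorem~\ref{mainB}). Both results follow from one local construction, Theorem~\ref{plug}. Throughout, \emph{analytic} means real-analytic and \emph{smooth} means $C^\infty$.

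\subsection{Analytic energy levels without closed characteristic}
Let $\omega_0$ be the standard symplectic form of $\R^{2n}$. The \emph{characteristics} of a hypersurface $M$ are the integral curves of $\ker(\omega_0|M)$. They are the orbits of every Hamiltonian having $M$ as a regular level.

\begin{conjecture*}[Hamiltonian Seifert conjecture, see \cite{Gi01}]
Every closed hypersurface of $\R^{2n}$ carries a closed characteristic.
\end{conjecture*}

This holds for hypersurfaces of contact type \cite{Vi87}, and for almost every regular level of a proper Hamiltonian \cite{HZ87,St90}. Smooth counterexamples for $2n\ge 6$ come from the works of Ginzburg \cite{Gi95,Gi97}, Herman \cite{He99} and Kerman \cite{Ke02}. In $\R^4$, Ginzburg and G\"urel \cite{GG03} gave a counterexample of class $C^2$. It is built on a Denjoy diffeomorphism, which limits its regularity. On the positive side, Fish and Hofer \cite{FH23} proved that the characteristic flow of a smooth closed hypersurface of $\R^4$ is never minimal, answering a question of Herman \cite{He98}.

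\begin{theo}\label{mainA}
For every $n\ge 2$, there is an analytic embedding of the sphere $S^{2n-1}$ into $\R^{2n}$ whose image has no closed characteristic. It can be chosen arbitrarily $C^0$-close to the standard embedding, and its image is a regular level of a proper analytic function on $\R^{2n}$.
\end{theo}

The substance of this theorem is the case $n=2$. For $n\ge3$ we only check that a plug of Kerman's type can be made analytic.

\subsection{Analytic volume-preserving flows without periodic orbit}
Seifert \cite{Se50} asked whether every nowhere vanishing vector field on $S^3$ has a periodic orbit. Counterexamples were found by Schweitzer \cite{Sc74} in class $C^1$, by Harrison \cite{Ha88} in class $C^2$ and by K.~Kuperberg \cite{Ku94} in class $C^\infty$. The last construction can be made analytic \cite{KK96}, but it does not preserve volume.

Among volume-preserving flows, G.~Kuperberg \cite{GK96} obtained on every closed $3$-manifold an example of class $C^1$ without periodic orbit, again from a Denjoy diffeomorphism, and a smooth example with finitely many periodic orbits. In contrast, Reeb flows on closed $3$-manifolds always have a periodic orbit \cite{Ta07}, and so do the nowhere vanishing analytic steady Euler flows on $S^3$ \cite{EG00}.

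\begin{theo}\label{mainB}
Let $M$ be a closed, connected, oriented analytic $3$-manifold with an analytic volume form. Then $M$ carries a nowhere vanishing analytic vector field which preserves this form and has no periodic orbit.
\end{theo}

\subsection{Sketch of proof and main plug theorem}\label{sketch}
A \emph{conservative flow} on an oriented $(2n-1)$-manifold $M$ is a smooth closed $2$-form $\omega$ with one-dimensional kernel. Its \emph{orbits} are the oriented integral curves of this kernel. A hypersurface of $\R^{2n}$ is always endowed with the restriction of $\omega_0$.

A \emph{transverse analytic structure} is a family of submersions $\phi_i:U_i\to\R^{2n-2}$, whose domains cover $M$, which pull back the standard symplectic form to $\omega$, and which locally differ from one another by analytic diffeomorphisms. It amounts to an atlas of Darboux charts on each transversal, such that all holonomy maps are analytic. Such a structure is enough for our purpose:

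\begin{proposition}\label{analytic}
Let $\omega$ be a conservative flow with a transverse analytic structure on a closed analytic manifold $M$.
\begin{enumerate}[(1)]
\item There is a smooth diffeomorphism of $M$ which sends $\omega$ to an analytic form.
\item If $\iota:M\to\R^{2n}$ is a smooth embedding with $\iota^*\omega_0=\omega$, then there are smooth embeddings $\iota'$, arbitrarily close to $\iota$, such that $\iota'^*\omega_0=\omega$ and $\iota'(M)$ is an analytic hypersurface.
\end{enumerate}
\end{proposition}

This is proved in \S\ref{sec:analytic}. It allows us to work with smooth cut-off functions, provided that the holonomy stays analytic. Similar uses of Grauert's theorem appear in \cite{KK96,Be23}.

Put $\T:=\R/\Z$. We denote by $(z,u,v)$ the points of $\R^4=\C\times\R^2$, and we set:
\[\ell:=\pi|z|^2-1,\qquad \theta:=\frac{\arg z}{2\pi}\in\T,\qquad \omega_0=d\ell\wedge d\theta+du\wedge dv\; .\]
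We will use two disks and a circle of $\C$:
\[D:=\{\ell\le 3\},\qquad \Sigma:=\{\ell\le 1\},\qquad \gamma:=\{\ell=0\}\; .\]
The trivial flow box is $N_0:=D\times[-2,2]\times\{0\}$, oriented so that $u$ increases along the orbits. A \emph{plug} is a compact smooth hypersurface $N\subset D\times[-2,2]\times\R$ such that:
\begin{itemize}
\item $N$ coincides with $N_0$ near $\partial(D\times[-2,2])\times\R$, and is diffeomorphic to $N_0$ by a map equal to the identity there;
\item $N$ has a transverse analytic structure, given by $z$ near $\partial N$;
\item an orbit which enters at $(z,-2,0)$ and leaves $N$ does so at $(z,2,0)$.
\end{itemize}
An orbit which enters and never leaves is \emph{trapped}. Plugs go back to Wilson \cite{Wi66}.

\begin{theorem}[Main plug theorem]\label{plug}
There is a plug which has a trapped orbit and no periodic orbit.
\end{theorem}

\begin{proof}[Sketch of proof]
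Let us recall K.~Kuperberg's idea \cite{Ku94}. Start from a rotationally symmetric plug with finitely many periodic orbits, which traps the orbits entering through $\gamma$. Insert a piece of this plug into the plug itself, so that each periodic orbit is sent back to $\gamma$. An orbit may now re-enter the plug before having left it. If each re-entry increases the radius $\ell$, then this recursion terminates and creates no periodic orbit. This condition is the \emph{radius inequality}.

Volume preservation obstructs this inequality. On a cross-section of a periodic orbit, the first integral $\ell$ has a critical point, whereas the radius of re-entry is a regular function vanishing at this point. So the inequality fails on about one half of the cross-section.

We hide this half inside an invariant solid torus $V$, which the entering orbits never visit. This raises two difficulties. First, $V$ must contain only finitely many periodic orbits, although the twist normally blows up along $\partial V$. Second, the inserted piece has to cross $\partial V$. If the twist were unbounded at the crossing, orbits from every entrance angle would meet it.

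Both difficulties are solved by balancing the twist of two degenerate saddles exactly against that of four other degenerate orbits. Then $V$ is filled, up to separatrices, by tori with one and the same irrational rotation. Moreover $\partial V$ has a \emph{window} where the twist vanishes. We cross $\partial V$ through this window, meeting only orbits which come from a part of the entrance that is not re-inserted.
\end{proof}

The complete proof is in \S\ref{sec:plug}. Its starting point is the following proposition, proved in \S\ref{sec:vortex}. Simpler symmetric conservative plugs with finitely many periodic orbits appear in \cite{GK96,Ci97}.

\begin{proposition}[Vortex plug]\label{vortex}
There is a plug $N_1$, invariant by the rotations of $z$, with the following properties. Put $P:=N_1\cap\{\ell\le1,\ |u|\le1\}$. Then $N_1$ and its transverse structure are those of $N_0$ outside $P$ and near $\partial P$. On $\{\ell\le-\frac12\}$, the plug $N_1$ is the product of a disk with a fixed arc of the $(u,v)$-plane. The function $\ell$ is constant on orbits. Finally, there is an invariant solid torus $V\subset \mathrm{int}\,P$, with smooth boundary contained in $\{\ell=0\}$, such that:
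\begin{enumerate}[$(P_1)$]
\item For $w\in\Sigma\setminus\gamma$, the orbit of $(w,-1,0)$ reaches $(w,1,0)$. For $w\in\gamma$, the forward orbit of $(w,-1,0)$ and the backward orbit of $(w,1,0)$ stay in $P$. These orbit pieces partition $P\setminus V$. We call them the \emph{passages}, and we call $w$ their \emph{label}.
\item There are eight periodic orbits. Six lie in $\partial V$. The other two lie in $\mathrm{int}\,V$, and near each of them $N_1$ is an analytic hypersurface
\[\pi|(u,v)-(u_c,v_c)|^2=\pm\alpha(\ell-\ell_c),\qquad\alpha\notin\mathbb Q,\]
with its natural transverse structure.
\item There is a compact arc $\delta_0$, nowhere tangent to the orbits, which starts transversally from the side $\{\ell=1,\ \theta=\frac12,\ |u|<1\}$ of $P$, runs in $P\setminus V$ and ends transversally on $\partial V$. Every point of $P\setminus V$ near $\delta_0$ has a label $w$ with $\ell(w)>0$ and $|\theta(w)-\frac12|<\frac14$.
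\end{enumerate}
\end{proposition}

\subsection{A consequence for rigidity}
An irrational ellipsoid of $\R^4$ has exactly two closed characteristics. It is the counterpart, for flows, of an irrational rotation. The following shows that no arithmetic condition restores Birkhoff's rigidity in this setting.

\begin{coro}\label{mainC}
\begin{enumerate}[(1)]
\item For every $k\ge0$, there is an analytic $3$-sphere in $\R^4$ with exactly $k$ closed characteristics.
\item For every irrational ellipsoid $E\subset\R^4$, there is an analytic $3$-sphere in $\R^4$ with exactly two closed characteristics, near which its flow is smoothly equivalent to that of $E$, but which is not topologically orbit equivalent to any ellipsoid.
\end{enumerate}
\end{coro}

These flows are not obtained as suspensions. In particular we do not settle Herman's question on Diophantine pseudo-rotations \cite[Q.~3.2]{He98}, \cite{FK18} in the analytic category. Also, our Hamiltonians have no reason to be entire, in contrast with the maps of \cite{Be22}. This leaves:

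\begin{question}
Does every compact regular level of a polynomial Hamiltonian on $\R^4$ carry a periodic orbit?
\end{question}

\section{Proof of the main theorems}

\subsection{Insertion of a plug}
Consider a conservative flow with a transverse analytic structure on a $3$-manifold $M$. Every point has a flow box whose transverse coordinate $z$ is a chart of this structure. If $M$ is a hypersurface of $\R^4$, this flow box extends to a Darboux chart in which $M=\{v=0\}$. Homotheties of $\R^4$ and translations in $z$ preserve characteristics and analyticity. So a plug can be shrunk and substituted for an arbitrarily small flow box, in such a way that a prescribed entering orbit of the plug continues a prescribed orbit of $M$.

The result is a conservative flow with a transverse analytic structure on the same manifold. In the case of a hypersurface, it is again a hypersurface, $C^0$-close to $M$. An orbit which crosses the plug leaves it where it would have left the flow box. Hence every new periodic orbit either lies inside the plug, or comes from an old periodic orbit which is not trapped. Thus Theorem~\ref{plug} gives:

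\begin{claim}\label{kill}
If there are finitely many periodic orbits, then any of them can be removed by inserting a plug, without changing the others and without creating new ones.
\end{claim}

\subsection{Proof of Theorem \ref{mainA}}
Assume first $n=2$. Take an irrational ellipsoid close to the unit sphere, and remove its two periodic orbits by Claim~\ref{kill}. Then Proposition~\ref{analytic}(2) gives an analytic sphere without closed characteristic. By Grauert's theorem (see \S\ref{sec:analytic}), its parametrization can be chosen analytic.

A closed analytic hypersurface of Euclidean space is two-sided. So its ideal sheaf is a trivial line bundle, and it is the regular zero set of a global analytic function \cite{Ca57}. Multiplying by a positive analytic function of fast growth, we make this function proper.

For $n\ge3$, it suffices to provide a plug as in Theorem~\ref{plug}, with $D$ a ball of $\C^{n-1}$; we then apply it to the $n$ periodic orbits of a non-resonant ellipsoid. Following the idea of \cite{Ke02}, we trap orbits on irrational tori. Let $(I,\theta)$ be the action-angle coordinates of $\C^{n-1}$. Fix $I^0$ with small positive coordinates, and $\nu\in\R^{n-1}$ with rationally independent coordinates. Let $y=Y(x,I)$ be the real solution of
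\begin{equation}\label{kerman}
y\,(y^2+x^2+|I-I^0|^2)=\nu\cdot(I-I^0)\; .
\end{equation}
This equation defines a regular analytic hypersurface near $I=I^0$, and $Y$ is analytic off the point $(0,I^0)$. Let $\chi$ and $\chi_1$ be bump functions with small supports, equal to $1$ near $0$ and $I^0$ respectively. Consider the graph:
\[v=W(u,I):=\chi_1(I)\big[\chi(u+1)Y(u+1,I)-\chi(u-1)Y(u-1,I)\big]\; .\]
By \eqref{kerman} it is a smooth hypersurface, analytic near the two invariant tori $\{u=\pm1,\ I=I^0\}$. These tori carry a linear flow of direction $\nu$. Elsewhere $I$ is constant, $u$ increases, and $d\theta/du=\partial_IW$. As $\int W\,du=0$, the ends match. The orbits entering with $I=I^0$ are trapped, and no orbit is periodic.

On the three intervals of $u$ complementary to small neighborhoods of $\pm1$, the shift $\int\partial_IW\,du$ is analytic near $I^0$. So the structure transported from the entrance agrees with the analytic structure near both tori. \qed

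\subsection{Proof of Theorem \ref{mainB}}
By Claim~\ref{kill} and Proposition~\ref{analytic}(1), it suffices to prove the next claim. Indeed, we then get an analytic conservative flow $\omega$ without periodic orbit, and the sought vector field $X$ is defined by $i_X\mathrm{vol}=\omega$.

\begin{claim}
The manifold $M$ carries a conservative flow with a transverse analytic structure and finitely many periodic orbits.
\end{claim}

\begin{proof}
As in \cite{GK96}, we use surgery. By the Lickorish--Wallace theorem \cite{Li62}, $M$ is obtained by Dehn surgery on a link in $S^3$. Endow $S^3$ with the flow of an irrational ellipsoid. After a small isotopy, the link avoids the two periodic orbits and is nowhere tangent to the flow. By orientability, each component is then the core of a thin transverse annulus.

A small multiple of the annulus $\{-\frac34\le\ell\le3\}$ embeds in this transverse annulus, preserving area and with isotopic core. By Lemma~\ref{surface} below, the embedding can be chosen analytic. We replace a flow box over it by $N_1\cap\{\ell\ge-\frac34\}$. This does not change the manifold. It adds eight periodic orbits, which are circles of the rotation action, hence isotopic to the given component.

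Consider one of the two interior orbits of $(P_2)$. A punctured neighborhood of it is $\T^2\times(0,\epsilon)$, with
\[\omega=d\rho\wedge(a_1\,d\theta_1+a_2\,d\theta_2),\qquad \rho:=|\ell-\ell_c|,\qquad a_1/a_2\notin\mathbb Q\; .\]
This expression keeps the same form in every basis of $\T^2$. Choose the basis in which the $\theta_1$-circle has the required surgery slope, and regard $(\rho,\theta_1)$ as symplectic polar coordinates on a disk. The form $\omega$ extends analytically to the new solid torus. It does not vanish, since $a_1\neq0$, and the core is its only periodic orbit. Doing this for every component gives $M$.
\end{proof}

\subsection{Proof of the corollary}
For (1), insert $k$ vortex plugs into an irrational ellipsoid, away from its periodic orbits. Then remove all but $k$ of the $8k+2$ periodic orbits by Claim~\ref{kill}.

For (2), insert the plug of Theorem~\ref{plug} into $E$, away from invariant neighborhoods of the two periodic orbits. A trapped orbit is not recurrent, whereas every orbit of an ellipsoid is recurrent.

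In both cases we conclude by Proposition~\ref{analytic}(2). \qed

\section{Construction of the plugs}

\subsection{The vortex plug: proof of Proposition \ref{vortex}}\label{sec:vortex}
We shall construct a smooth surface $F$ in the space of $(u,v,\ell)$, by describing its plane slices $C_\ell$. Then we will put:
\[N_1:=\{(z,u,v):\ z\in D,\ |u|\le2,\ (u,v)\in C_{\ell(z)}\}\; .\]
The circle over a critical point of $\ell|F$ is a periodic orbit. Elsewhere we can parametrize $F$ locally by $(\sigma,\ell)$ and write $du\wedge dv=a\,d\sigma\wedge d\ell$. Then:
\begin{equation}\label{rotation}
\omega_0|N_1=d\ell\wedge(d\theta-a\,d\sigma)\; .
\end{equation}
So an orbit runs along a regular arc of $C_\ell$, and $\theta$ increases by $\int a\,d\sigma$. This is the rate at which the arc sweeps area when $\ell$ varies. In other words:
\begin{quote}
$(*)$ Around a closed curve of $C_\ell$, or between two points near which $C_\ell$ does not depend on $\ell$, the variation of $\theta$ is, up to sign, the $\ell$-derivative of the signed area bounded by the curve.
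\end{quote}

\paragraph{Step 1: the slice $C_0$.}
Take a rectangle with rounded corners, symmetric about the axis $\{v=0\}$. This axis crosses its vertical sides at two points $O_-$ (left) and $O_+$ (right). The union of the rectangle and the axis has five edges: the \emph{entrance} and \emph{exit} half-lines, and the \emph{upper}, \emph{middle} and \emph{lower} edges, which join $O_-$ to $O_+$. We bend a compact piece of the entrance edge, so that the route entrance--upper--exit bounds zero signed area with the axis. This graph is $C_0$; see Figure~\ref{fig}. We mark two \emph{stop points} on each horizontal side of the rectangle. The stop points and the \emph{saddles} $O_\pm$ are the six \emph{vertices}.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.9]
\draw[thick,rounded corners=10pt] (-2.5,-1) rectangle (2.5,1);
\draw[thick] (-6.5,0)--(-5.8,0) .. controls (-5.2,0) and (-5.3,-1.4) .. (-4.5,-1.4) .. controls (-3.7,-1.4) and (-3.8,0) .. (-3.2,0)--(4.8,0);
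\foreach \p in {(-2.5,0),(2.5,0),(-1.3,1),(1.3,1),(-1.3,-1),(1.3,-1)} \fill \p circle (2.2pt);
\node[above left] at (-2.5,0) {$O_-$};
\node[above right] at (2.5,0) {$O_+$};
\node[above] at (0,1) {\small window};
\node at (0,0.5) {$\ell<0$};
\node at (0,-0.5) {$\ell>0$};
\node at (4,1) {$\ell>0$};
\node at (4,-1) {$\ell<0$};
\end{tikzpicture}
\caption{The slice $C_0$ and its six vertices. The boundary of each of the four regions is followed by a component of $C_\ell$, for small $\ell$ of the indicated sign.}\label{fig}
\end{figure}

\paragraph{Step 2: the local models.}
Let $(x,y)$ be the coordinates $(u,v)$ centered at a vertex. Near this vertex, $F$ is defined as the graph of:
\begin{equation}\label{models}
\ell=\pm\,xy\,(x^2+y^2)\quad\text{at }O_\pm,\qquad\qquad \ell=-k\,y\,(y^2+x^4)\quad\text{at a stop point.}
\end{equation}
For the moment regard these two models as defined on the whole plane. They are invariant by the scalings $(\lambda x,\lambda y,\lambda^4\ell)$ and $(\lambda x,\lambda^2y,\lambda^6\ell)$ respectively.

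In the first model, each branch of a level curve cuts off from its quadrant a finite area. By scaling and symmetry this area is $c|\ell|^{1/2}$, with the same $c>0$ for all four quadrants. In the second model, a level curve is a graph over the $x$-axis. It lies below the axis if $\ell>0$, and above it if $\ell<0$. It bounds with the axis the area $c'|\ell/k|^{1/2}$, for some $c'>0$. We choose $k>0$ so that this area is also $c|\ell|^{1/2}$.

We now cut off the tails of these models without changing the areas. Fix a small $\sigma_0>0$. Along a half-edge issuing from a vertex, let $\sigma\ge\sigma_0$ be the distance to the vertex. For small $\ell$, the level curve is there the normal graph of
\[Y(\sigma,\ell)=\pm\sigma\,\Upsilon(\ell/\sigma^4)\qquad\text{or}\qquad Y(\sigma,\ell)=\pm\sigma^2\,\Upsilon\big(\ell/(k\sigma^6)\big),\]
where $\Upsilon$ is the inverse of $t\mapsto t+t^3$. Let $\chi$ be a smooth function equal to $1$ near $\sigma_0$ and to $0$ on $[2\sigma_0,\infty)$. Let $\beta$ be a bump function of integral $1$, supported in $(2\sigma_0,3\sigma_0)$. We replace $Y$ by:
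\begin{equation}\label{tail}
\chi(\sigma)Y(\sigma,\ell)+\beta(\sigma)\int_{\sigma_0}^\infty\big(1-\chi(\sigma')\big)Y(\sigma',\ell)\,d\sigma'\; .
\end{equation}
This function has the same integral as $Y$. It vanishes for $\ell=0$ and for $\sigma\ge3\sigma_0$. It is holomorphic in $\ell$ on a disk around $0$ which does not depend on $\sigma$. Outside these neighborhoods of the vertices we put $C_\ell:=C_0$. This defines a smooth embedded surface for $|\ell|$ small.

\paragraph{Step 3: the cancellation.}
For small $\ell>0$, the slice $C_\ell$ has two components. One is an arc which follows the entrance, upper and exit edges. The other is a closed curve which follows the middle and lower edges.

The two corners of the arc each raise the area below it by $c\sqrt\ell$. The two upper stop points each lower this area by $c\sqrt\ell$. So the signed area of the arc is constant, equal to zero. The closed curve loses $c\sqrt\ell$ at each of its two corners, and gains $c\sqrt\ell$ at each of the two lower stop points. So its area is constant too.

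For $\ell<0$ the same holds, with the upper and lower edges exchanged. The constant signed area of the arc is then non-zero, which is harmless.

Finally, consider a point of the upper edge halfway between the two stop points; we call it the \emph{window}. For $\ell>0$, the arc meets exactly one corner and one stop point before the window. So the area of this part of the arc is also constant.

\paragraph{Step 4: closing the surface.}
Take $\epsilon>0$ small. Replace $C_\ell$ by $C_{\kappa(\ell)}$, where $\kappa$ is smooth, odd, non-decreasing, equal to the identity near $0$ and locally constant on $\{|\ell|\ge\epsilon\}$. Fix an irrational $\alpha>0$. For $|\ell|\le2\epsilon$, replace a central piece of the middle edge by the graph $v=-\alpha\ell\,\beta_1(u)$, where $\beta_1\ge0$ is a bump function of integral $1$. The closed curve now bounds the area
\begin{equation}\label{area}
A-\alpha|\ell|,
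\end{equation}
where $A$ is half the area of the rounded rectangle.

For $|\ell|\ge2\epsilon$, continue the closed curve by an isotopy which moves it inwards, strictly decreases its area, and ends with concentric circles shrinking to a point. We parametrize this isotopy so that \eqref{area} keeps holding. The closed curves thus form two \emph{caps}, whose tips are paraboloids.

Meanwhile the arc stays fixed. For $\ell<0$ it stays fixed forever. For $\ell>0$, once the cap has disappeared, we move the arc to the axis by a compactly supported isotopy with constant signed area. Such an isotopy is obtained from an arbitrary one by adding a bump far to the left.

The scaling $(\lambda u,\lambda v,\lambda^2\ell)$ preserves derivatives of areas. So we can assume that $C_\ell$ is the axis for $\ell\ge\frac12$, that it is constant for $\ell\le-\frac12$, and that it differs from the axis only in $\{|u|<\frac12\}$.

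The two caps, glued along the middle edge, form a closed disk $\Delta\subset F$. Its boundary is the rounded rectangle, which is a smooth curve of $F$. The rest of $F$ is covered by the arcs: it consists of two half-planes glued along the entrance and exit edges. Thus $F$ is a plane, and $N_1$ is diffeomorphic to $N_0$ relative to the boundary. We put $V:=\Delta\times\T$.

\paragraph{Step 5: the orbits.}
By $(*)$ and Step 3, an orbit entering with $\ell\ne0$ leaves with the same value of $z$. The orbits over the entrance edge converge to the circle over $O_-$, and those over the exit edge converge backwards to the circle over $O_+$. This gives $(P_1)$.

By $(*)$ and \eqref{area}, over each closed curve the return map is the rotation of angle $\pm\alpha$. So these tori contain no periodic orbit. Over an edge of $C_0$ the orbits move monotonically between vertices. Hence the periodic orbits are the circles over the six vertices and the two tips. This gives $(P_2)$.

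Choose a curve in $F$, transverse to the slices, which runs through the arcs from $\ell=1$ down to the window. We take it with $(u,v)$ constant near both ends. By $(*)$ and Step 3, the variation of $\theta$ from the entrance to this curve is a smooth function of $\ell\in[0,1]$, vanishing near $0$ and $1$. So the curve lifts to an arc $\delta_0$ along which the label has angle $\frac12$. Near the end of $\delta_0$, the set $P\setminus V$ is $\{\ell>0\}$ and the label is $z$. This gives $(P_3)$.

\paragraph{Step 6: the transverse structure.}
Near the circles over the vertices and the tips, $N_1$ is an analytic hypersurface, and we take its natural transverse structure. On the transversals $\{\sigma=\mathrm{const}\}$ along the edges, we declare $(\ell,\theta)$ analytic near $\ell=0$. By \eqref{rotation} and \eqref{tail}, the holonomy between two such transversals on the same half-edge is $(\ell,\theta)\mapsto(\ell,\theta+b(\ell))$ with $b$ analytic. The same holds along the rest of the edges. So we get a transverse analytic structure near $\{\ell=0\}$.

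We extend it to the passages with $\ell\neq0$ by transport from the entrance. As the ends match, it is given by $z$ at the exit. On each cap, take a curve transverse to the slices, which starts as one of the above transversals and ends radially at the tip. Declare $(\ell,\theta)$ analytic over this curve. The return map is a rotation of constant angle, so this defines a structure on the cap, and it agrees with the previous ones at both ends. \qed

\subsection{Self-insertion: proof of Theorem \ref{plug}}\label{sec:plug}
We will modify the holonomy of $N_1$ along two transverse disks. These are the entrance and exit faces of $P$, each extended by a long thin band which comes back into $P$.

\subsubsection{The band}
For $L>3$ and $\eta>0$ small, let
\[Q_\eta:=[-\tfrac12,L]\times[-\eta,\eta],\]
with coordinates $(s,t)$ and area form $ds\wedge dt$. Glue $Q_\eta\cap\{s\le1\}$ into $\Sigma$ by $(s,t)=(\ell,\theta)$. This gives a surface $S=\Sigma\cup Q_\eta$. We call $S\setminus\Sigma$ the \emph{band}.

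\begin{claim}\label{band}
There are $L$, $C$, $\eta_0$ and two disjoint transverse embeddings $j^\pm:\Sigma\cup Q_{\eta_0}\to N_1$, which pull back $\omega_0$ to the area form and satisfy the following for all $\eta\le\eta_0$.
\begin{enumerate}[$(J_1)$]
\item Near $\Sigma$, it holds $j^\pm(w)=(w,\pm1,0)$. For $w$ in the band, the orbit of $j^-(w)$ next meets $j^-(S)\cup j^+(S)$ at $j^+(w)$.
\item The set $B$ of points of the band sent by $j^-$ into $P$ is a terminal portion of the band. The map $z\circ j^-$ embeds the rest of the band into $D\setminus\Sigma$, as a strip which comes back to $\partial\Sigma$ near the angle $\frac12$.
\item There is a set $Z\subset B\cap\big((1,L-1)\times\{0\}\big)$ of eight points, such that $j^-(Z)$ meets each periodic orbit.
\item Let $p=(s,t)\in B$ be such that $j^-(p)$ lies on a passage, with label $w$. Then
\[\text{either}\quad w\notin Q_\eta\ \text{ and }\ \ell(w)>0,\qquad\text{or}\quad t>0\ \text{ and }\ |\ell(w)|+\dist(p,Z)^2\le Ct\; .\]
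\end{enumerate}
\end{claim}

\begin{proof}
We first draw the core $\delta$ of the band. It leaves the entrance face of $P$ radially at the angle $0$. It runs outside $P$, above an embedded arc of $D\setminus\Sigma$, to the origin of $\delta_0$. It follows $\delta_0$ and enters $V$. From then on it stays in $\mathrm{int}\,V$, except at six points. It crosses each of the two interior periodic orbits. At each of the other six periodic orbits, it touches $\partial V$ from inside with a quadratic contact, transversally to that orbit.

The arc $\delta$ can be chosen embedded and nowhere tangent to the flow. Indeed $\mathrm{int}\,V$ is connected, and for a curve in dimension three these conditions are generic.

Thicken $\delta$ to a narrow transverse strip which extends the entrance face. Choose on it coordinates $(s,t)$ with $\omega_0=ds\wedge dt$ and $\delta=\{t=0\}$, extending $(\ell,\theta)$. We parametrize $\delta$ so that its eight special points have $s<L-1$. This defines $j^-$, and gives $(J_2)$ and $(J_3)$. The side $\{t>0\}$ is determined by the direction of $\delta$. We choose the direction in which $\delta$ passes each contact point so that the exterior of $V$ lies on this side.

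We obtain $j^+$ by pushing $j^-$ forward along the flow. Near $\Sigma$ we push from $u=-1$ to $u=1$. Along the band the pushing time decreases, and it is very small well before the band returns to $P$. This gives $(J_1)$.

For $\eta_0$ small, $j^-(B)$ meets $P\setminus V$ only near $\delta_0$ and near the six contact points. Near $\delta_0$, property $(P_3)$ gives the first alternative of $(J_4)$. Near a contact point $(s_0,0)$, the surface $\partial V$ cuts the strip along a curve $t=f(s)$, with $f(s)\ge c(s-s_0)^2$ and $c>0$. The passages meet the strip in $\{t>f(s)\}$. The smooth function $\ell\circ j^-$ vanishes on $\{t=f(s)\}$, and it equals $\ell(w)$ on the passage with label $w$. This gives the second alternative.
\end{proof}

Let $\cA$ be the analytic structure on $S$ induced, through $j^-$, by the transverse structure of $N_1$. It is the standard structure near $\Sigma$.

\subsubsection{The insertion map}
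Next we stretch a thin finger of $\Sigma$ along the band.

\begin{claim}\label{finger}
For $\eta$ small enough, there is a Hamiltonian diffeomorphism $h$ of $S$, supported in the interior of $Q:=Q_\eta$, such that:
\begin{enumerate}[$(H_1)$]
\item $h$ is generated by a Hamiltonian whose $C^0$-norm is $O(\eta)$;
\item $h^{-1}(Z)\subset\gamma$;
\item if a passage with label $w$ contains $j^-(p)$, with $p\in B$, then $w':=h^{-1}(p)\in Q$ satisfies
\[\text{either}\quad w\notin Q\ \text{ and }\ \ell(w)>0,\qquad\text{or}\quad s(w')>0\ \text{ and }\ s(w')\ge2|\ell(w)|\; ;\]
\item near $\Sigma\cap h^{-1}(B)$, the map $h$ is analytic from the standard structure to $\cA$.
\end{enumerate}
\end{claim}

Property $(H_3)$ is our radius inequality.

\begin{proof}
In the rectangle $Q_1$, choose a closed region $W$, bounded by a smooth simple arc, which coincides with $\{s\le0\}$ near $\partial Q_1$ and has the same area. We ask that $W\cap\{s\ge1\}\subset\{t\le0\}$, and that $\partial W$ contain $[1,L-1]\times\{0\}$. So $W$ has a thin finger lying just below this segment.

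By Moser's argument, there is a compactly supported Hamiltonian diffeomorphism $h_1$ of $Q_1$ which sends $\{s\le0\}$ onto $W$. On $\{s\ge1,\ t\ge0\}$ the function $s\circ h_1^{-1}$ is non-negative. It vanishes only at points of $\partial W\cap\{t=0\}$, and there its $t$-derivative is positive. So it is at least $c\,t$ on this set, for some $c>0$.

Let $h_0$ be the conjugate of $h_1$ by $(s,t)\mapsto(s,\eta t)$. It satisfies $(H_1)$ and $(H_2)$. If $\eta$ is so small that $c/\eta\ge2C+1$, then:
\begin{equation}\label{radius}
s\circ h_0^{-1}(s,t)\ge(2C+1)\,t\qquad\text{for }s\ge1,\ t\ge0\; .
\end{equation}

The compact set $\Sigma\cap h_0^{-1}(B)$ lies in the interior of $Q$; let $K$ be a compact neighborhood of it there. We apply Lemma~\ref{surface} to the structure $h_0^*\cA$. This gives a Hamiltonian diffeomorphism $g$ of $Q$, arbitrarily $C^\infty$-close to the identity, tangent to the identity at each point of $h_0^{-1}(Z)$, and analytic near $K$ from $h_0^*\cA$ to the standard structure. Put $h:=h_0\circ g^{-1}$.

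For $g$ close enough to the identity, $(H_1)$, $(H_2)$ and $(H_4)$ hold. Moreover, by the tangency condition:
\[|s\circ h^{-1}(p)-s\circ h_0^{-1}(p)|\le C^{-1}\,\dist(p,Z)^2\qquad\text{for all }p\in Q\; .\]
In the second alternative of $(J_4)$, the right-hand side is at most $t$. Then \eqref{radius} gives $s(w')\ge2Ct$, which is positive and at least $2|\ell(w)|$. This is $(H_3)$.
\end{proof}

We now modify $N_1$ in a thin flow box just before $j^-(Q)$, and in another one just after $j^+(Q)$. By the coisotropic neighborhood theorem \cite{MS17}, each of these boxes has a Darboux neighborhood $Q\times[-a,a]^2$ in which $N_1=\{v=0\}$. As the embeddings $j^\pm$ were fixed before $\eta$, the number $a$ does not depend on $\eta$.

We replace $\{v=0\}$ by a graph $\{v=H(s,t,u)\}$, with $H$ compactly supported. The holonomy across this graph is the Hamiltonian diffeomorphism generated by $H$, with $u$ as time. By $(H_1)$, for $\eta$ small, we can realize in this way $h^{-1}$ in the first box and $h$ in the second. We get a smooth embedded hypersurface $N_2$, isotopic to $N_1$ relative to the boundary.

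The orbits of $N_2$, called \emph{new} orbits, are described by the following rule. They follow the \emph{old} orbits, those of $N_1$, except that:
\begin{equation}\label{rule}
\begin{array}{l}
\text{on reaching }j^-(p),\text{ they restart from }j^-(h^{-1}(p));\\[2pt]
\text{on reaching }j^+(w),\text{ they restart from }j^+(h(w)).
\end{array}
\end{equation}

\subsubsection{Absence of periodic orbits}
Let the \emph{slab} $\Omega$ be the union of the old orbit segments from $j^-(w)$ to $j^+(w)$, for $w$ in the band. When a new orbit restarts from $j^-(w)$, we say that it \emph{calls} $w$. We say that $w$ \emph{returns} if this orbit later reaches $j^+(w)$. By $(J_1)$, every point of the band returns.

By \eqref{rule}, if a new orbit reaches $j^-(p)$ and $h^{-1}(p)$ returns, then this orbit later restarts from $j^+(p)$. Thus, as long as its calls return, a new orbit \emph{follows} an old one: each crossing of $\Omega$ is merely replaced by a finite excursion.

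\begin{claim}\label{aperiodic}
The hypersurface $N_2$ has a trapped orbit and no periodic orbit. An orbit which enters at $(z,-2,0)$ and leaves $N_2$ does so at $(z,2,0)$.
\end{claim}

\begin{proof}
\emph{(a) Every $w\in Q$ with $s(w)\ne0$ returns, and all the points called in the meantime lie in $Q\cap\{s>0\}$.}

We argue by induction on the least $m\ge0$ such that $2^m|s(w)|>1$. If $m=0$, then $w$ is in the band. Otherwise $w\in\Sigma\setminus\gamma$. The passage with label $w$ is compact, so it crosses $\Omega$ finitely many times. As $w\in Q$, by $(H_3)$ each crossing calls a point $w'\in Q$ with $s(w')\ge2|s(w)|$. These points return by induction. So the new orbit follows the whole passage, up to $j^+(w)$.

\emph{(b) Singular orbits.} We call a new orbit \emph{singular} if it calls a point of $\gamma$, or reaches a point of $j^+(\gamma)$. By $(H_3)$, along a passage with label in $\gamma$, all the calls are in $Q\cap\{s>0\}$. By (a) they return, and no point of $\gamma$ is called during these excursions.

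So after calling $w\in\gamma$, a new orbit follows the forward passage with label $w$ forever, and never calls $w$ again. Likewise, before reaching $j^+(w)$, a new orbit has followed the backward passage with label $w$ forever, without reaching $j^+(\gamma)$. Thus a singular orbit is not periodic, and does not join the two ends of $N_2$. The orbit entering at $(w,-2,0)$, with $w\in\gamma\setminus Q$, is trapped. Also, every point outside $\Omega$ of a passage with label in $\gamma$ lies on a singular orbit.

\emph{(c) Along a non-singular orbit, every call returns.} Let $w$ be called; then $w\notin\gamma$. If $w\in Q$ we apply (a). Otherwise the passage with label $w$ makes finitely many calls. These are in $Q$, and not in $\gamma$, so they return by (a). Hence $w$ returns.

Consequently, a non-singular orbit through a point outside $P\cup\Omega$ follows the vertical line $\{z=\mathrm{const}\}$, with excursions in place of its pieces in $P\cup\Omega$. So it leaves $N_2$ with the same value of $z$. This shows that the ends match.

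\emph{(d) There is no periodic orbit.} Suppose that $\Gamma$ is one. By (b) it is non-singular, and by (c) it has no point outside $P\cup\Omega$. It meets $j^\pm(S)$ in finitely many points.

Assume that $\Gamma$ has a point in $V\setminus\Omega$. Then it follows forever an old orbit contained in $V$. If this old orbit meets $j^-(S)$ infinitely many times, it repeats a point. If not, it eventually coincides with $\Gamma$. In both cases it is periodic. By $(J_3)$ and $(H_2)$, the orbit $\Gamma$ then calls a point of $\gamma$, a contradiction.

So all the points of $\Gamma$ outside $\Omega$ lie on passages. There are such points, since $\Gamma$ is outside $\Omega$ just after restarting from $j^+(S)$. By (b) their labels are not in $\gamma$, and by (c) the orbit $\Gamma$ follows each of these passages to its end. Among the finitely many $w'\in\Sigma$ such that $\Gamma$ reaches $j^+(w')$, choose one for which $|\ell(w')|$ is minimal. Note that $\ell(w')\neq0$.

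The orbit restarts from $j^+(p)$, with $p=h(w')$, and stays in $P\cup\Omega$. So $p\in B$, and $j^-(p)$ lies on a passage; let $w$ be its label. The orbit $\Gamma$ follows this passage and reaches $j^+(w)$. If $w\notin Q$, then $h(w)=w$ and $\Gamma$ leaves $P\cup\Omega$, which is impossible. Hence $w\in Q$, and $(H_3)$ gives $|\ell(w)|\le\frac12|\ell(w')|$. This contradicts the choice of $w'$.
\end{proof}

\subsubsection{The transverse analytic structure}
The map $h$ is not analytic everywhere. We compensate for this by changing the analytic structure of the disk $D$.

\begin{claim}\label{structure}
There is a compactly supported area-preserving diffeomorphism $e$ of $\mathrm{int}\,D$ such that $N_2$ has a transverse analytic structure given by $e\circ z$ near $\partial N_2$.
\end{claim}

Claims \ref{aperiodic} and \ref{structure} imply Theorem~\ref{plug}: the image of $N_2$ by the symplectomorphism $(z,u,v)\mapsto(e(z),u,v)$ is the sought plug.

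\begin{proof}[Proof of Claim \ref{structure}]
Let $E$ be the closure of $S\setminus B$, and put $\pi:=z\circ j^-$. Near $E$, the map $\pi$ is an area-preserving local diffeomorphism to $D$, analytic from $\cA$ to the standard structure. By $(J_2)$ it is injective on $E$, except that it glues the arc $E\cap B$ to an arc of $\partial\Sigma\setminus Q$.

Consider the compact set $K:=\pi(E\cap h(\Sigma))$. Near each of its points, push forward the standard structure by the local diffeomorphism $\pi\circ h$. At a double point of $\pi$, both determinations give the standard structure. On the sheet $\Sigma$ this holds because $h$ is the identity there, and on the other sheet it holds by $(H_4)$. So we obtain an analytic structure on a neighborhood of $K$. By Lemma~\ref{surface}, it coincides near $K$ with the pull-back $\cD$ of the standard structure by a compactly supported area-preserving diffeomorphism $e$ of $\mathrm{int}\,D$.

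Endow $S$ with the structure $\cG$ equal to $\pi^*\cD$ near $E$ and to $\cA$ near $B$. The two definitions agree near $E\cap B$, because $\cD$ is standard near $\partial\Sigma\setminus Q$. Moreover:
\begin{equation}\label{key}
h^*\cG\ \text{ is the standard structure near }\Sigma\; .
\end{equation}
At the points sent by $h$ into $E$, this is the definition of $\cD$. At those sent into $B$, it is $(H_4)$.

We define the transverse structure of $N_2$ on three pieces:
\begin{itemize}
\item on $P\setminus\Omega$, it is the structure of $N_1$;
\item outside $P\cup\Omega$, it is the pull-back of $\cD$ by $z$;
\item on $\Omega$, it is transported along the orbits from $h^*\cG$.
\end{itemize}
Let us check that these fit together. Along the side of $P$ and away from $\Omega$, the structure $\cD$ is standard. Where $\Omega$ is attached to the side of $P$, the structure $h^*\cG$ is standard by \eqref{key}. Along the free sides of $\Omega$, the map $h$ is the identity, and $\cG$ is the structure of the surrounding piece.

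It remains to consider the two jumps. Just before $j^-(S)$ and just after $j^+(S)$, the structure induced on $S$ is $\cG$. Just after $j^-(S)$ and just before $j^+(S)$, it is $h^*\cG$: over the band by definition, and over $\Sigma$ by \eqref{key}. So the jumps \eqref{rule} are analytic, and the structure extends by transport across the two thin boxes which realize them.
\end{proof}

\section{Analytic lemmas}\label{sec:analytic}
We use two classical facts. The first is the approximation theorem of Morrey and Grauert \cite{Gr58}: every analytic manifold embeds analytically in a Euclidean space, and so analytic maps are dense among the smooth maps between analytic manifolds. The second is that a solution of a linear elliptic equation with analytic coefficients is analytic wherever the right-hand side is.

\subsection{Lemma for the surfaces}
An \emph{analytic structure} on a surface with an area form is an atlas of smooth area-preserving charts whose transition maps are analytic.

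\begin{lemma}\label{surface}
Let $U\subset\R^2$ be open, let $\cA$ be an analytic structure on $U$, let $K\subset U$ be compact and let $Z\subset K$ be finite. Then there is a Hamiltonian diffeomorphism $g$, generated by an arbitrarily $C^\infty$-small Hamiltonian with compact support in $U$, which is tangent to the identity at each point of $Z$ and which is analytic near $K$ from $\cA$ to the standard structure.
\end{lemma}

\begin{proof}
Fix compact subsurfaces $K_1,K_2$ with $K\Subset K_1\Subset K_2\subset U$. Below, ``small'' refers to the $C^\infty$-topology. Approximate the identity near $K_2$ by a map $g_1$ which is analytic from $\cA$ to the standard structure. It pushes the area form forward to $(1+\rho)\,dx\wedge dy$, where $\rho$ is small and analytic.

Let $\varphi$ be the Newtonian potential of $\chi\rho$, where $\chi$ is a fixed cut-off function supported in $\mathrm{int}\,K_2$ and equal to $1$ near $K_1$. Near $K_1$, the form $\varphi_x\,dy-\varphi_y\,dx$ is a small analytic primitive of $\rho\,dx\wedge dy$. Moser's argument then gives an analytic map $g_2$, close to the identity, such that $g_2\circ g_1$ preserves area near $K_1$.

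Choose one point $z_i$ in each bounded component of $\C\setminus K_1$. The multivalued Hamiltonians $\arg(z-z_i)$ have analytic flows near $K_1$, whose fluxes span $H^1(K_1,\R)$. Composing $g_2\circ g_1$ with these flows for small times, we make its flux zero.

The time-one maps of small polynomial Hamiltonians realize all the area-preserving $1$-jets at $Z$ which are close to the identity, by the implicit function theorem. Composing with one of them, we obtain a map $g_3$ which is moreover tangent to the identity on $Z$.

The map $g_3$ is close to the identity and has zero flux, so it has a small generating function on $K_1$. We multiply this function by a fixed cut-off, supported in $\mathrm{int}\,K_1$ and equal to $1$ near $K$. The resulting generating function defines $g$.
\end{proof}

\subsection{Proof of Proposition \ref{analytic}}
(1) We use Haefliger's graph construction \cite{Hae71}. Let $\phi_i:U_i\to\R^{2n-2}$ be finitely many charts of the transverse structure covering $M$. Near a point of $U_i\cap U_j$ it holds $\phi_i=g_{ij}\circ\phi_j$, for a unique germ $g_{ij}$ of analytic symplectomorphism. These germs satisfy the cocycle relation.

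Glue neighborhoods of the graphs of the $\phi_i$ in $U_i\times\R^{2n-2}$ by the maps $(x,y)\mapsto(x,g_{ij}(y))$. After shrinking the cover and these neighborhoods, the result is a Hausdorff analytic manifold $\mathcal E$. The symplectic form of the second factor defines a closed analytic $2$-form $\hat\omega$ on $\mathcal E$. The graphs define a smooth map $f_0:M\to\mathcal E$, which is transverse to $\ker\hat\omega$ and satisfies $f_0^*\hat\omega=\omega$.

Approximate $f_0$ by an analytic map $f_1$, and join them by a path $(f_t)$ of maps close to $f_0$. Each $f_t$ is transverse to $\ker\hat\omega$. So there is a smooth time-dependent vector field $X_t$ on $M$ such that:
\[\partial_tf_t+Df_t(X_t)\in\ker\hat\omega\; .\]
Let $\psi_t$ be its flow. By Cartan's formula, $(f_t\circ\psi_t)^*\hat\omega$ does not depend on $t$. Hence $\psi_1$ sends $\omega$ to the analytic form $f_1^*\hat\omega$.

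\medskip
(2) By (1), after changing the analytic structure of $M$ by a smooth diffeomorphism, we can assume that $\omega$ is analytic. Approximate $\iota$ by an analytic embedding $\iota_1$. The form $\iota_1^*\omega_0-\omega$ is small, exact and analytic. Fix an analytic Riemannian metric on $M$. By Hodge theory this form equals $d\beta$, with $\beta$ small, and $\beta$ is analytic by elliptic regularity.

Fix an analytic map $r_0$ from a neighborhood of $\iota(M)$ to $M$, such that $r_0\circ\iota$ is a diffeomorphism. Put $r:=(r_0\circ\iota_1)^{-1}\circ r_0$. It is analytic, it satisfies $r\circ\iota_1=\id$, and its derivatives are bounded independently of $\iota_1$. So, on a fixed neighborhood of $\iota(M)$, the forms
\[\omega_t:=\omega_0-t\,d(r^*\beta),\qquad t\in[0,1],\]
are symplectic and analytic, and $\iota_1^*\omega_1=\omega$. The Moser vector field of this path is analytic and small. It yields an analytic map $\Phi$, defined near $\iota(M)$ and close to the identity, such that $\Phi^*\omega_0=\omega_1$. The embedding $\iota':=\Phi\circ\iota_1$ has analytic image, and $\iota'^*\omega_0=\omega$. \qed

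\end{document}
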